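\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\sO}{\mathcal O}
\newcommand{\sH}{\mathcal H}
\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The variational conjecture for $G$-connections and $p$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
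We prove that for almost all $p$ the generic $p$-adic radius of convergence of a regular
connection is constant in an algebraic isomonodromic family. We deduce the variational
statements suggested by the conjectures of Bombieri--Dwork and of Grothendieck--Katz: if one
member of the family is a $G$-connection, or is globally nilpotent, or is semisimple with
vanishing $p$-curvatures, then so are the others. We also show that a $G$-connection can be
recognized on a single transversal hyperplane section.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Grothendieck's variational conjecture predicts that a cohomology class on the total space of a
smooth projective family is algebraic on all fibers as soon as it is algebraic on one of them.
The conjecture is open, but conditions which are expected to characterize algebraic classes,
such as being a Hodge class, are known to pass from one fiber to the others.

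For flat bundles the role of algebraicity is played by geometric origin. Lam and Litt
\cite[Sec.~14]{LL25} formulate a variational meta-conjecture: a property which is expected to
characterize geometric origin should pass from one fiber to the others. On the de Rham side such
properties are provided by the Bombieri--Dwork conjecture \cite{And89}. They concern the
$p$-curvature and the $p$-adic convergence of solutions for almost all $p$. In this note we prove
the variational statement for them.

\smallskip

We first fix the terminology. A morphism $f\colon X\to S$ of smooth connected quasi-projective
complex varieties is {\it good} if $X=\Xb\setminus D$, where $\Xb\to S$ is smooth and projective
with connected fibers and $D$ is a relative simple normal crossings divisor, possibly empty. A
{\it flat bundle} is an algebraic vector bundle with an integrable connection which has regular
singularities at infinity. By \cite{Del70} this is the same as a complex local system.

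A {\it model} of finitely many such data is a descent to a finitely generated subring
$A\subset\C$ which is smooth over $\Z$. We always allow ourselves to enlarge $A$. The letter $W$
stands for the ring of Witt vectors of an algebraically closed field $k$ of characteristic $p>0$.
For a flat bundle $E$ and a homomorphism $A\to W$ one has the {\it generic radius of convergence}
$R(E_W)\in(0,1]$, see Subsection~\ref{ss:reminder}.

We say that $E$ is {\it globally nilpotent}, resp.\ has {\it vanishing $p$-curvatures}, if for
some model the $p$-curvature is nilpotent, resp.\ zero, over every closed point of $\Spec A$. It is
{\it globally convergent} if for some model $R(E_W)=1$ for all $A\to W$. If $E$ is defined over a
number field, it has a radius $R_v(E)$ at each finite place $v$, and it is a {\it $G$-connection}
if $\sum_v\log(1/R_v(E))<\infty$, see \cite{And89,DGS94}. Frobenius structures are recalled in
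Subsection~\ref{ss:frob}.

\medskip

The following theorem is our main result. It is proved in Section~\ref{sec:proof}.

\begin{thm}\label{thm:main}
Let $f\colon X\to S$ be a good morphism, let $E$ be a flat bundle on $X$ and let $s,t\in S(\C)$.
Each of the following properties holds for $E_s=E|_{X_s}$ if and only if it holds for
$E_t=E|_{X_t}$:
\begin{itemize}
\item[1)] to be globally nilpotent;
\item[2)] to be globally convergent;
\item[3)] to be a $G$-connection, if $(X_s,E_s)$ and $(X_t,E_t)$ are defined over a number field;
\item[4)] to have Frobenius structures;
\item[5)] to be semisimple with vanishing $p$-curvatures.
\end{itemize}
\end{thm}

There is no assumption on the rank, the dimension or the rigidity of $E$, and in 1)--4) none on
semisimplicity. We do not prove that geometric origin itself passes from $E_s$ to $E_t$.

The difficulty is already visible in 1). The characteristic polynomial of the $p$-curvature is
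horizontal, but in characteristic $p$ a horizontal section which vanishes on $X_s$ is only forced
to vanish there to order $p$. We deduce 1)--3) from a statement which holds prime by prime and
uniformly on the base.

\begin{thm}\label{thm:radius}
Let $f\colon X\to S$ be a good morphism and let $E$ be a flat bundle on $X$. There is a model such
that for every $A\to W$ the function
\[
S(W)\to(0,1],\qquad t\mapsto R(E_t)
\]
is constant.
\end{thm}

The proof has three steps. If $R(E_W)<1$, we descend $E$ along Frobenius as long as this is
possible. The obstruction to the next descent is a multivalued logarithmic $1$-form in
characteristic $p$, and the radius goes up on a subvariety exactly if the form vanishes on it.
The number of descents is not bounded, but the forms lie in a family of finite type over $A$. So
for large $p$ they behave as in characteristic zero, where they are closed and cannot vanish on
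one fiber without vanishing on all of them. It remains to exclude that the form comes from the
base. To this end we replace $E$ by a {\it framed} flat bundle, which is determined by one fiber,
and we show that it converges along the base at least as well as along the fibers.

The first two steps also give a Lefschetz theorem.

\begin{thm}\label{thm:lef}
Let $U=Y\setminus B$, where $Y\subset\mathbb P^N_\C$ is smooth, connected and projective of
dimension $\ge2$ and $B$ is a simple normal crossings divisor. Let $Z\subset U$ be cut out by a
hyperplane which is transversal to $Y$ and to all strata of $B$. For a flat bundle $E$ on $U$
there is a model such that $R(E_W)=R(E_W|_Z)$ for every $A\to W$.

In particular, if the data are defined over a number field, $E$ is a $G$-connection if and only if
$E|_Z$ is one.
\end{thm}

The Grothendieck--Katz conjecture asserts that a flat bundle with vanishing $p$-curvatures has
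finite monodromy. As the monodromy group of $E_t$ does not depend on $t$, part 5) of
Theorem~\ref{thm:main} and Katz's theorem \cite{Kat72} have the following consequence.

\begin{cor}\label{cor:gk}
If $E_s$ is semisimple and satisfies the Grothendieck--Katz conjecture, then so does every $E_t$.
This applies if $E_s$ is the Gau{\ss}--Manin connection on the $i$-th cohomology of a smooth
projective family over $X_s$.
\end{cor}

The family in the corollary is not assumed to deform with $X_s$.

\begin{rmk}
For 1), 2), 3) and 5) it is enough to start with a flat bundle on $X_s$ whose isomorphism class has
finite orbit under $\pi_1(S,s)$, see Remark~\ref{rmk:orbit}. Regularity cannot be dropped, as the
connection $d-d(tx)$ on $\mathbb A^2\to\mathbb A^1$, $(x,t)\mapsto t$, shows.
\end{rmk}

The analog of Theorem~\ref{thm:main} for variations of Hodge structure is due to Jost--Zuo
\cite{JZ01}, Katzarkov--Pantev \cite{KP02} and Esnault--Kerz \cite{EK24}; see \cite{Lit24} for a
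survey, and \cite{LZ17} for a rigidity theorem of this kind for $p$-adic local systems. Part 4) is
the easy one. Its proof is Dwork's deformation argument \cite{Dwo69}, and we include it for
completeness. For rigid connections on projective varieties, global nilpotence and Frobenius
structures are established by Esnault--Groechenig \cite{EG20}. Shiho \cite{Shi10} detects
overconvergence at a fixed prime by restricting to all curves, whereas Theorem~\ref{thm:lef} needs
a single curve for almost all primes.

Several of our tools are known in other forms. The multivalued form of
Section~\ref{sec:radius} is a version of Xiao's refined radii \cite{Xia12}. Transporting a
property of a bounded family of Higgs bundles from $\C$ to characteristic $p$ is a method of
\cite{EG20}. Replacing an extension to $X$ by one which is controlled by a fiber is a step in
\cite{EK24}. We do this by means of a quotient of the group ring of the fiber, a device which is
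familiar from the work of Litt and Petrov on Galois actions, see for example \cite{Pet23}.

\section{Spectral polynomials}\label{sec:spectral}

In this section we study the vanishing of multivalued $1$-forms on subvarieties.

\subsection{The complex case}

Let $U=Y\setminus B$, where $Y$ is a smooth connected projective variety over an algebraically
closed field and $B$ is a simple normal crossings divisor. Consider a polynomial
\[
P=T^n+a_1T^{n-1}+\dots+a_n,\qquad a_j\in H^0(Y,\Sym^j\Omega^1_Y(\log B)).
\]
We call $P$ {\it spectral} if its value at every geometric point $u$ of $U$ is a product of factors
$T-\eta$ with $\eta\in\Omega^1_U|_u$; compare \cite{CN20}. The map
$(\eta_1,\dots,\eta_n)\mapsto\prod(T-\eta_j)$ is finite, so its image is closed and it suffices to
check the condition at the generic point. We say that $P$ is {\it trivial on} a smooth subvariety
$Z\subset U$ if each $a_j$ has image zero in $\Sym^j\Omega^1_Z$.

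For a good morphism $f\colon X\to S$ we fix such a compactification $Y$ of $X$ which contains $\Xb$
as an open subset.

\begin{prop}\label{prop:fiber}
Over $\C$, a spectral polynomial on $X$ which is trivial on one fiber $X_s$ is trivial on all
fibers.
\end{prop}

\begin{proof}
We may assume $\dim S>0$. Choose a generically finite surjection $\pi\colon Y'\to Y$, with $Y'$
smooth and projective, such that $P$ splits over $\C(Y')$, such that $\pi^{-1}(B)$ has normal
crossings and such that $\Sigma=\pi^{-1}(\Xb_s)$ is a divisor. Let $\eta$ be a root of $P$. Its
coordinates in a local basis of $\pi^*\Omega^1_Y(\log B)$ are integral over $\sO_Y$, hence regular.
So $\eta$ defines a global logarithmic form on $Y'$, which is closed by
\cite[Cor.~3.2.14]{Del71}.

Locally on $\Xb$ choose coordinates $x_i,y_j,t_l$, where the $x_i$ define the components $D_i$ of
$D$ and the $t_l$ come from $S$. Write
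\[
\eta=\sum b_i\dlog x_i+\sum c_j\,dy_j+\sum e_l\,dt_l .
\]
The functions $b_i$ and $c_j$ are roots of the polynomials obtained by evaluating $P$ on the
vertical vector fields $x_i\partial/\partial x_i$ and $\partial/\partial y_j$. So they vanish on
$\Sigma$. The residue of a coefficient of $P$ along the closure of $D_i$ in $Y$ is a regular
function, hence a constant. This constant is zero, since $D_i$ meets $\Xb_s$. So $b_i$ also
vanishes on $\pi^{-1}(D_i)$.

Let $z=0$ be the equation of a prime divisor of $\pi^{-1}(\Xb)$ at a general point. There
$x_i=z^{m_i}u_i$ with a unit $u_i$, and
\[
b_i\dlog x_i=m_i(b_i/z)\,dz+b_i\dlog u_i .
\]
If $m_i>0$ then $z$ divides $b_i$. Hence $\eta$ is holomorphic on $\pi^{-1}(\Xb)$. If the divisor
is a component of $\Sigma$, then $z$ divides all $b_i$ and $c_j$, and the $t_l$ are constant on it.
So the pullback of $\eta$ to this component is zero.

It follows that at each point of $\Sigma$ the form $\eta$ has a unique germ of a primitive which
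vanishes on $\Sigma$. These germs glue to a holomorphic function $h$ on a neighborhood of $\Sigma$.
By properness this neighborhood contains the compact space $\pi^{-1}(\Xb_t)$ for $t$ close to $s$,
and $h$ is locally constant on it. Looking at points where $\pi$ is \'etale we see that the images
of the $a_j$ in $\Sym^j\Omega^1_{X/S}$ vanish on a non-empty analytic open set, hence everywhere.
\end{proof}

\begin{cor}\label{cor:hyperplane}
In the setting of Theorem~\ref{thm:lef}, a spectral polynomial on $U$ which is trivial on $Z$ is
equal to $T^n$.
\end{cor}

\begin{proof}
The transversal hyperplane sections of $U$ form a good morphism $X\to S$. Pull back the polynomial
to a compactification of $X$ which maps to $Y$. By Proposition~\ref{prop:fiber} it is trivial on
all these sections. So its roots at a general point $u$ vanish on a general hyperplane in $T_uU$.
As $\dim U\ge2$ they are zero.
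\end{proof}

\subsection{Positive characteristic}

\begin{prop}\label{prop:spread}
Fix $n$. For a suitable model, Proposition~\ref{prop:fiber} and Corollary~\ref{cor:hyperplane} hold
for spectral polynomials of degree $n$ over $k$, for every homomorphism $A\to k$ to an
algebraically closed field.
\end{prop}

\begin{proof}
We may assume that the modules $H^0(Y_A,\Sym^j\Omega^1(\log B))$, $1\le j\le n$, are free and
compatible with base change. The polynomials $P$ are then the points of an affine space $\mathbb A$
over $A$. By Chevalley's theorem the triples $(P,s,t)$ such that $P$ is spectral, trivial on $X_s$
and not trivial on $X_t$ form a constructible subset of $\mathbb A\times_AS_A\times_AS_A$. By
Proposition~\ref{prop:fiber} it has no point over $A\hookrightarrow\C$. So its image in $\Spec A$
is constructible and misses the generic point, and it becomes empty after localizing $A$. The proof
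for Corollary~\ref{cor:hyperplane} is the same.
\end{proof}

\section{The radius of convergence}\label{sec:radius}

In this section we attach a spectral polynomial to a connection of radius less than $1$. We put
$K=W[1/p]$, $|p|=1/p$ and $\omega=|p|^{1/(p-1)}$.

\subsection{Reminder on differential modules}\label{ss:reminder}

Let $Y$ be a smooth $W$-scheme with integral special fiber and let $B$ be a relative simple normal
crossings divisor. A {\it chart} is an affine open subset which meets $Y_k$, together with \'etale
coordinates $x_1,\dots,x_d$ such that $B$ is defined by $x_1\cdots x_d$. Some of the $x_i$ may be
units, and the charts cover $Y_k$. Let $C$ be the $p$-adic completion of the coordinate ring of a
chart. Put $\partial_i=\partial/\partial x_i$ and $\delta_i=x_i\partial_i$, and let
$\varphi\colon C\to C$ be the lift of the absolute Frobenius with $\varphi(x_i)=x_i^p$.

The completion $F$ of the fraction field of $C$ for the $p$-adic norm does not depend on the chart.
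It has uniformizer $p$ and residue field $k(Y_k)$. A {\it differential module} is a finite
dimensional $F$-vector space $V$ with an integrable connection. Its {\it radius} is
\[
R(V)=\min\Big\{1,\ \liminf_{|\alpha|\to\infty}|\partial^\alpha/\alpha!|_V^{-1/|\alpha|}\Big\}
=\min_i\ \omega/|\partial_i|_{{\rm sp},V},
\]
where $|\cdot|_V$ is the operator norm for any norm on $V$ and $|\cdot|_{{\rm sp},V}$ is the
spectral norm. Note that $x^\alpha\partial^\alpha/\alpha!=\binom{\delta}{\alpha}$. For a bundle $E$
with integrable connection on $Y\setminus B$ we put $R(E)=R(E\otimes F)$.

We use the following standard facts \cite{Ked10,KX10}. The radius is independent of the chart and
is unchanged by extension of $k$. It is the same for $V$ and $V^{\oplus r}$, and it does not
decrease on passing to subquotients. The connection $E$ is trivial on the open polydisc of radius
$R(E)$ around every $W$-point of $Y\setminus B$. If $k'\supset k$ and a $W(k')$-point reduces to the
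generic point of $Y_k$, then $R(E)$ is the largest radius $\le1$ with this property at that point.

Let $K'/K$ be a finite extension with uniformizer $\varpi$, and let $c\in K'$ satisfy $c=1$ or
$0<|c|<1$. A {\it $c$-lattice} is a lattice $\Lambda\subset V\otimes_KK'$ which is stable under all
$c\partial_i$.

\begin{lem}\label{lem:lattice}
Let $V$ have dimension $n$.
\begin{itemize}
\item[i)] If $R(V)<\omega$, then $R(V)=\omega|p|^{u/v}$ with positive integers $u,v$ and $v\le n$.
\item[ii)] A $c$-lattice $\Lambda$ exists if and only if $R(V)\ge\omega|c|$.
\item[iii)] In this case $R(V)>\omega|c|$ if and only if all $c\partial_i$ are nilpotent on
$\Lambda/\varpi\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $i$ and a cyclic vector $v$ for $\partial_i$, with
$(\partial_i^n+b_1\partial_i^{n-1}+\dots+b_n)v=0$. By a theorem of Christol--Dwork
\cite[Thm.~6.5.3]{Ked10},
\[
\max\{1,|\partial_i|_{{\rm sp},V}\}=\max\{1,|b_1|,|b_2|^{1/2},\dots,|b_n|^{1/n}\}.
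\]
This gives i). If $R(V)\ge\omega|c|$, it shows that the lattice spanned by the $(c\partial_i)^jv$,
$0\le j<n$, is stable under $c\partial_i$. So the commuting operators $c\partial_i$ are power
bounded, and applying all monomials in them to a lattice generates a $c$-lattice. Conversely, the
norm defined by a $c$-lattice satisfies $|c\partial_i|\le1$. The spectral norm of $c\partial_i$ is
then less than $1$ if and only if some power of it maps $\Lambda$ to $\varpi\Lambda$. This proves
ii) and iii).
\end{proof}

For $c=1$, part iii) says that an integral connection has nilpotent $p$-curvature if and only if
its radius is greater than $\omega$.

\subsection{Frobenius antecedents}

A {\it log module} on a chart is a finitely generated projective $C[1/p]$-module $M$ with an
integrable connection with logarithmic poles along $B$. It is a closed subspace of $V=M\otimes F$,
and we write $R(M)=R(V)$. Thus
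\begin{equation}\label{eq:taylor}
\Big|\binom{\delta}{\alpha}\Big|_M\,\rho^{|\alpha|}\longrightarrow0
\qquad\text{for every }\rho<R(M).
\end{equation}

\begin{lem}\label{lem:ante}
Let $V$ have dimension $n$ and radius $R(V)>\omega$.
\begin{itemize}
\item[i)] Up to isomorphism there is a unique differential module $V'$ with $\varphi^*V'\cong V$
and $R(V')>\omega^p$. It satisfies $R(V')=R(V)^p$.
\item[ii)] If $V$ comes from a log module $M$, then $V'$ comes from a log module $M'$, and there is
a horizontal map $\varphi^*M'\to M$ which is bijective after inverting $x_1\cdots x_d$.
\item[iii)] If $p>n+1$, the isomorphism class of $V'$ does not depend on the chart.
\end{itemize}
\end{lem}

One calls $V'$ the {\it antecedent} of $V$.

\begin{proof}
Part i) is the theorem of Christol--Dwork \cite{CD94}, see \cite[Thm.~10.4.2]{Ked10} and
\cite[Sec.~1.4]{KX10}, applied to one variable after the other. We recall the construction. For
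$\zeta\in\mu_p^d$ we have $|\zeta_i-1|\le\omega$, so the series
\[
[\zeta]=\sum_\alpha(\zeta-1)^\alpha\binom{\delta}{\alpha}
\]
converge on $V\otimes K(\mu_p)$. They define an action of $\mu_p^d$ which is semilinear over
$x_i\mapsto\zeta_ix_i$. The projectors $e_j=p^{-d}\sum_\zeta\zeta^{-j}[\zeta]$, for
$j\in\{0,\dots,p-1\}^d$, are defined over $K$ and are $\varphi(F)$-linear. Then $V'$ is $e_0V$, with
scalars acting through $\varphi$ and with the operators $\delta_i/p$.

By \eqref{eq:taylor} the $e_j$ preserve $M$. The ring $C$ is free over $\varphi(C)$ with basis the
$x^j$. So the direct summand $M'=e_0M$ is finitely generated and projective over $\varphi(C)[1/p]$.
It is stable under the $\delta_i/p$ and spans $V'$. After inverting the $x_i$ we have
$e_jM=x^je_0M$. This proves ii).

For iii) we claim that $R(V')>|p|$. This is clear if $R(V')\ge\omega$. Otherwise
$R(V')=\omega|p|^{u/v}$ as in Lemma~\ref{lem:lattice}, and $R(V')>\omega^p=\omega|p|$ gives
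$u/v\le1-1/n$. The claim follows from $1/(p-1)<1/n$. If $\tilde\varphi$ is the Frobenius lift of a
second chart, then $|\varphi(x_i)-\tilde\varphi(x_i)|\le|p|$. So the Taylor series of $V'$ converges
and defines a horizontal isomorphism $\tilde\varphi^*V'\cong\varphi^*V'$. We conclude by the
uniqueness in i) for the second chart.
\end{proof}

\subsection{The spectral polynomial of a connection}

Assume $R(V)\ge\omega|c|$ and let $\Lambda$ be a $c$-lattice. We define a monic polynomial $P_c(V)$
of degree $n$ with coefficients in $\Sym\Omega^1_{k(Y_k)}$.

If $|c|<1$, then $c\nabla$ reduces to a Higgs field $\theta=\sum\theta_i\dlog x_i$ on
$\Lambda/\varpi\Lambda$, where $\theta_i$ is induced by $c\delta_i$. We put $P_c(V)=\det(T-\theta)$.

If $c=1$, then $\nabla$ reduces to a connection. Its $p$-curvature is
$\psi=\sum\theta_i\Fr^*\dlog x_i$, where now $\theta_i$ is induced by $\delta_i^p-\delta_i$. As the
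$\theta_i$ commute with the connection, the coefficients of $\det(T-\psi)$ are horizontal, hence
$p$-th powers. We define $P_1(V)$ by $\Fr^*P_1(V)=\det(T-\psi)$.

In both cases the $\theta_i$ are commuting linear operators, so $P_c(V)$ is a product of linear
factors over an algebraic closure of $k(Y_k)$. The definition does not involve the chart. Nor does
it depend on $\Lambda$, since the Jordan--H\"older factors of $\Lambda/\varpi\Lambda$ with its
operators $c\partial_i$ do not. By Lemma~\ref{lem:lattice},
\begin{equation}\label{eq:detect}
P_c(V)\ne T^n\quad\Longleftrightarrow\quad R(V)=\omega|c| .
\end{equation}

\begin{lem}\label{lem:regular}
Let $M$ be a log module with $R(M)\ge\omega|c|$.
\begin{itemize}
\item[i)] The coefficients of $P_c(M)$ with respect to the $\dlog x_i$ lie in $C/p$.
\item[ii)] If the divisor $Z=\{x_d=1\}$ has integral special fiber, then $R(M|_Z)\ge\omega|c|$ and
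$P_c(M|_Z)$ is the restriction of $P_c(M)$ to $Z_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $C'=C\otimes_W\sO_{K'}$, which is a regular ring, and put $N=(M\otimes K')\cap\Lambda$. Write
$M\otimes K'$ as a direct summand of $C'[1/p]^a$. The elements of norm $\le1$ in $C'[1/p]$ are those
of $C'$, so $N\subset p^{-b}C'^a$ for some $b$. Thus $N$ is a finitely generated $C'$-module with
$N[1/p]=M\otimes K'$. Its bidual lies in $N[1/p]$ and in $N_{(\varpi)}\subset\Lambda$, so $N$ is
reflexive. It is stable under the $c\delta_i$.

The $C/p$-module $N/\varpi N$ is finitely generated of rank $n$, it embeds into
$\Lambda/\varpi\Lambda$, and it is stable under the $\theta_i$. As $C/p$ is normal, this gives i).

For ii) consider the prime ideal $\mathfrak q=(\varpi,x_d-1)$. The ring $C'_{\mathfrak q}$ is regular
of dimension two, so the reflexive module $N_{\mathfrak q}$ is free. Hence
$N_{\mathfrak q}/(x_d-1)$ spans a $c$-lattice for $M|_Z$. Both polynomials in ii) are the
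characteristic polynomial formed with $\theta_1,\dots,\theta_{d-1}$ on
$N_{\mathfrak q}/\mathfrak qN_{\mathfrak q}$.
\end{proof}

\begin{prop}\label{prop:poly}
Assume that $Y$ is projective. Let $E$ be a bundle of rank $n<p-1$ on $Y$ with an integrable
connection with logarithmic poles along $B$. Let $Z$ run through the closed subschemes of
$Y\setminus B$ which are smooth over $W$ with integral special fiber.
\begin{itemize}
\item[i)] One has $R(E|_Z)\ge R(E)$.
\item[ii)] If $R(E)<1$, there is a spectral polynomial $P\ne T^n$ of degree $n$ on
$Y_k\setminus B_k$, independent of $Z$, such that $R(E|_Z)>R(E)$ if and only if $P$ is trivial on
$Z_k$.
\end{itemize}
\end{prop}

\begin{proof}
Around the generic point of $Z_k$ choose a chart in which all $x_i$ are units and
$Z=\{x_{e+1}=\dots=x_d=1\}$. After shrinking it, all $\{x_j=\dots=x_d=1\}$ with $j>e$ have integral
special fiber. The estimate \eqref{eq:taylor} passes from a log module $M$ to its quotient $M|_Z$.
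So $R(M|_Z)\ge R(M)$, which gives i).

Let $m\ge0$ be minimal with $R(E)^{p^m}\le\omega$, and let $V_m$ be the $m$-th iterated antecedent
of $E\otimes F$. By Lemma~\ref{lem:ante} it is independent of the chart, and on each chart it comes
from a log module $M_m$. By Lemma~\ref{lem:lattice} we can choose $c$ with $R(V_m)=\omega|c|$. Put
$P=P_c(V_m)$. Lemma~\ref{lem:regular}~i), applied to all charts, shows that its coefficients are
global sections of the $\Sym^j\Omega^1_{Y_k}(\log B_k)$. So $P$ is spectral, and $P\ne T^n$ by
\eqref{eq:detect}.

On the chart adapted to $Z$ the lift $\varphi$ preserves $Z$. By Lemma~\ref{lem:ante}~ii) and the
inequality above, the restriction to $Z$ of an antecedent is the antecedent of the restriction.
Hence $R(M_m|_Z)=R(E|_Z)^{p^m}$. Applying Lemma~\ref{lem:regular}~ii) $d-e$ times we see that
$P_c(M_m|_Z)$ is the restriction of $P$. We conclude by \eqref{eq:detect}.
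\end{proof}

\section{Framed flat bundles}\label{sec:framed}

A flat bundle pulled back from $S$ can have small radius although it is trivial on the fibers. In
this section we get rid of such contributions. We assume that the good morphism $f\colon X\to S$
has an algebraic section $\sigma$.

\subsection{Construction}

A flat bundle $G$ on $X$ is {\it framed} by a horizontal section $e$ of $\sigma^*G$ if for all
$t\in S$ the map
\begin{equation}\label{eq:frame}
\End_\nabla(G_t)\to G|_{\sigma(t)},\qquad u\mapsto u(e_t)
\end{equation}
is bijective.

\begin{lem}\label{lem:framed}
For a flat bundle $E$ on $X$ there is a framed flat bundle $G$ with horizontal maps
\[
G\hookrightarrow E\otimes f^*\sigma^*E^\vee,\qquad G\otimes f^*\sigma^*E\twoheadrightarrow E .
\]
\end{lem}

\begin{proof}
Fix $s\in S$ and put $x=\sigma(s)$. As $f$ is a topological fiber bundle, $\pi_1(X,x)$ is generated
by $\sigma_*\pi_1(S,s)$ and by the image of $\pi_1(X_s,x)$, which is normal. On the fiber
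$\End(E|_x)$ of $E\otimes f^*\sigma^*E^\vee$ the first group acts by conjugation and the second one
by left multiplication. Both preserve the subalgebra $\mathcal A$ spanned by the monodromy of
$E_s$. This defines $G$, and $1\in\mathcal A$ defines $e$. The endomorphisms of $\mathcal A$ as a
representation of $\pi_1(X_s,x)$ are the right multiplications. This gives \eqref{eq:frame} at $s$,
and then at every $t$ by parallel transport. The second map is the evaluation.
\end{proof}

So if $E$ has rank $r$, then for every $t$ we have
\begin{equation}\label{eq:mutual}
G_t\hookrightarrow E_t^{\oplus r},\qquad G_t^{\oplus r}\twoheadrightarrow E_t .
\end{equation}

We also write $G$ for Deligne's logarithmic extension to $Y$ whose residues have eigenvalues with
real part in $[0,1)$. This extension is functorial and compatible with restriction to $\Xb_t$, so in
\eqref{eq:frame} we may take the endomorphisms of the logarithmic connection on $\Xb_t$. In this
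form the bijectivity of \eqref{eq:frame} is a constructible condition on $t$. We choose the model
such that it holds at all points of $S_A$.

\subsection{Convergence along the base}

Let $\Delta$ be a connected admissible open subset of the rigid analytic space of $S_K$.

\begin{lem}\label{lem:gm}
Let $N$ be a vector bundle on $\Xb_\Delta$ with an integrable connection with logarithmic poles
along $D$. The sections of $N$ which are horizontal along the fibers form a vector bundle with
connection $\sH(N)$ on $\Delta$, and its fiber at $t$ is $H^0(\Xb_t,N_t)^\nabla$.
\end{lem}

\begin{proof}
The relative logarithmic de Rham cohomology sheaves are coherent \cite{Kie67} and carry the
Gau{\ss}--Manin connection. So all of them are locally free, and therefore they commute with base
change.
\end{proof}

We repeatedly use that a horizontal map of bundles with connection on a smooth connected space
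has constant rank.

\begin{prop}\label{prop:base}
Let $G$ be framed, let $x\in X(W)$ and put $t=f(x)$. Then $G$ is trivial on the open polydisc in $X$
with center $x$ and radius $R(G_t)$.
\end{prop}

\begin{proof}
Fix $\rho<R(G_t)$ in $p^{\mathbb Q}$, and let $\Delta$ be the closed polydisc of radius $\rho$ around
$t$ in $S$. We first extend $G_t$ to $\Xb_\Delta$ without using $G$.

Cover the special fiber of $\Xb_t$ by charts $U_a$ whose coordinates are restrictions of relative
coordinates of $(\Xb,D)$ over $S$. These identify the formal completion of $\Xb$ along $U_{a,k}$
with a product. So they define a retraction $r_a$ from the part of $\Xb_\Delta$ lying over $U_{a,k}$
to the corresponding part of $\Xb_t$, compatible with $D$. On an overlap the coordinates satisfy
$r_b^*x_i=(1+u_i)\,r_a^*x_i$, where the $u_i$ are integral functions in the ideal of $\Xb_t$. Thus
$|u_i|\le\rho$, and by \eqref{eq:taylor} the Taylor series
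\[
\sum_\alpha u^\alpha\,r_a^*\binom{\delta}{\alpha}\colon\ r_b^*G_t\to r_a^*G_t
\]
converge. They are horizontal isomorphisms and satisfy the cocycle condition. So the $r_a^*G_t$ glue
to a logarithmic connection $\tilde G$ on $\Xb_\Delta$ with $\tilde G_t=G_t$.

By construction $\tilde G$ is trivial on the polydisc of radius $\rho$ around every point of
$X_t(W)$. As $\sigma$ is defined over $W$, it maps $\Delta$ into this polydisc around $\sigma(t)$.
So $e_t$ extends to a horizontal section $\tilde e$ of $\sigma^*\tilde G$. Consider the horizontal
map
\[
\sH(\Hom(\tilde G,G))\to\sigma^*G|_\Delta,\qquad u\mapsto u(\tilde e).
\]
At $t$ it is the map \eqref{eq:frame}, so it is an isomorphism. The preimage of $e$ is a horizontal
morphism $\tilde G\to G$ which is the identity over $t$. On the polydisc of radius $\rho$ around $x$
it is an isomorphism, since it is one at $x$. Hence $G$ is trivial there.
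\end{proof}

\subsection{The radius of a framed bundle}

\begin{thm}\label{thm:framed}
For a framed flat bundle $G$ there is a model such that $R(G_t)=R(G_W)$ for every $A\to W$ and every
$t\in S(W)$.
\end{thm}

\begin{proof}
Let $n$ be the rank of $G$. We invert $(n+1)!$ in $A$ and arrange that
Proposition~\ref{prop:spread} holds. By Proposition~\ref{prop:poly}~i) we may assume $R(G_W)<1$.

Let $k'$ be an algebraic closure of $k(X_k)$. Lift the generic point of $X_k$ to $x\in X(W(k'))$ and
put $\tau=f(x)$. The radius of triviality of $G$ at $x$ is $R(G_W)$. So Proposition~\ref{prop:base}
over $W(k')$ gives $R(G_W)\ge R(G_\tau)$.

We now replace $W$ by $W(k')$, which changes neither $R(G_W)$ nor $R(G_t)$. Let $P$ be the spectral
polynomial of Proposition~\ref{prop:poly}. By the inequality just proved it is not trivial on the
special fiber of $X_\tau$. By Proposition~\ref{prop:spread} it is not trivial on the special fiber
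of $X_t$. Hence $R(G_t)=R(G_W)$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorems~\ref{thm:radius} and~\ref{thm:lef}}\label{ss:proofradius}

The base change of $f$ along $X\to S$ is good and has the diagonal as a section. Every complex point
and every $W$-point of $S$ lifts to $X$, as $f$ is smooth and surjective. So from now on we assume
that $f$ has a section, and we let $G$ be as in Lemma~\ref{lem:framed}. We choose the model such that
the two maps of that lemma are locally split maps of bundles over $A$. Then \eqref{eq:mutual} holds
for all $t\in S(W)$, and Theorem~\ref{thm:framed} gives
\begin{equation}\label{eq:final}
R(E_t)=R(G_t)=R(G_W).
\end{equation}
This proves Theorem~\ref{thm:radius}.

For Theorem~\ref{thm:lef} we apply Proposition~\ref{prop:poly} to a model of a logarithmic extension
of $E$, after inverting the small primes. If $R(E_W)=1$ we use part i). Otherwise $P\ne T^n$, so $P$
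is not trivial on $Z_k$ by Proposition~\ref{prop:spread}, and we use part ii).

\subsection{Proof of Theorem~\ref{thm:main}, parts 1)--3)}

We enlarge $A$ such that $s,t\in S(A)$. Then $R(E_{s,W})=R(E_{t,W})$ for all $A\to W$, which gives
2). As $A$ is smooth over $\Z$, every $A\to\overline\F_p$ lifts to $W(\overline\F_p)$. So 1) follows
from Lemma~\ref{lem:lattice}~iii).

For 3) let $L\subset\C$ be a number field of definition. We may assume that $A$ contains $\sO_L$ and
that the two given descents to $L$ are compatible with our model. Almost every place $v$ of $L$ lies
under a closed point of $\Spec A$, and is therefore induced by some $A\to W(\overline\F_p)$. Hence
$R_v(E_s)=R_v(E_t)$ for almost all $v$. The remaining radii are positive and do not affect the
convergence of the sum.

\subsection{Proof of Theorem~\ref{thm:main}, part 4)}\label{ss:frob}

Choose a model of a logarithmic extension of $E$ to $\Xb$, with $2$ invertible and $s,t\in S(A)$. Let
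$A\to W(\F_q)$ be a homomorphism, let $K_q=W(\F_q)[1/p]$ and let $Q$ be a power of $q$. The pullbacks
of $E$ under local logarithmic lifts of the $Q$-Frobenius are glued by the Taylor series, which
converges as $|p|<\omega$. This gives a logarithmic connection $\Fr_Q^*E$ on the $p$-adic completion
of $\Xb$. The construction commutes with restriction to the fibers $\Xb_s$ and $\Xb_t$, where the
result is algebraic. We say that $E_s$ {\it has Frobenius structures} if for some model and every
$A\to W(\F_q)$ there is a $Q$ such that $\Fr_Q^*E_s\cong E_s$ on $X_{s,K_q}$.

Let $b$ bound the order of the poles of such an isomorphism along $D_s$. Lemma~\ref{lem:gm} holds over
$K_q$ with the same proof. We apply it to $N=\Hom(\Fr_Q^*E,E)(bD)$ on the generic fiber $\Delta$ of the
$p$-adic completion of $S$. Taking the determinant along $\sigma$ defines a horizontal map
\[
\Sym^r\sH(N)\to\sigma^*\Hom(\det\Fr_Q^*E,\det E).
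\]
It is non-zero at $s$, hence at $t$. So some horizontal map $\Fr_Q^*E_t\to E_t$ on $X_{t,K_q}$ is
invertible at $\sigma(t)$, and thus everywhere.

\subsection{Proof of Theorem~\ref{thm:main}, part 5)}

Assume that $E_s$ is semisimple with vanishing $p$-curvatures. By \eqref{eq:mutual} the same holds for
$G_s$. So $E_t$ and $G_t$ are semisimple, and it is enough to show that $G_t$ has vanishing
$p$-curvatures. By Theorem~\ref{thm:framed} and Lemma~\ref{lem:lattice}~iii) the bundle $G$ is globally
nilpotent on the total space $X$.

A finitely generated linear group has a neat subgroup of finite index. Let $U\to X$ be a connected
finite \'etale covering on which the monodromy group of $G$ is neat. By Katz's theorem
\cite[Thm.~13.0]{Kat70} the monodromy of $G|_U$ at infinity is quasi-unipotent, hence unipotent. Let
$Z_0$ and $Z_1$ be connected components of the preimages of $X_s$ and $X_t$. They are fibers of a fiber
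bundle from $U$ to a finite covering of $S$, so their fundamental groups have the same image in
$\pi_1(U)$.

By Proposition~\ref{prop:app} every simple subquotient of $G|_U$ has vanishing $p$-curvatures on $Z_1$.
As $G|_{Z_1}$ is semisimple, it is the direct sum of the restrictions of these subquotients. Since
$Z_1\to X_t$ is \'etale and surjective, $G_t$ has vanishing $p$-curvatures. This completes the proof of
Theorem~\ref{thm:main}.

\begin{rmk}\label{rmk:orbit}
Suppose that only a flat bundle $E_s$ on $X_s$ with finite orbit is given, and let $E_t$ be its
transport along a path. After base change the isomorphism class of $E_s$ is fixed and $f$ has a
section, so that $\pi_1(X)=\pi_1(X_s)\rtimes\pi_1(S)$. The annihilator of the monodromy representation
in $\C[\pi_1(X_s)]$ is stable under $\pi_1(S)$. The quotient by this ideal defines a framed bundle $G$
which satisfies \eqref{eq:mutual} at $s$ and at $t$. Nothing else is used in the proofs of 1), 2), 3)
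and 5).
\end{rmk}

\appendix

\section{Vanishing of the $p$-curvature on subvarieties}

In this appendix we treat nilpotent $p$-curvature, which the spectral polynomial does not see. Let
$U=Y\setminus B$ be as in Section~\ref{sec:spectral}, over $\C$, and fix an ample line bundle on $Y$.
Let $Z_0,Z_1\subset U$ be smooth connected closed subvarieties whose fundamental groups have conjugate
images in $\pi_1(U)$. We fix a prime $\ell$ and invert it in $A$.

\begin{lem}\label{lem:higgs}
Fix $n$. For a suitable model the following holds for every $A\to k$ with $k$ algebraically closed. Let
$(H,\theta)$ be a slope stable logarithmic Higgs bundle of rank $n$ on $Y_k$, with $\theta$ nilpotent
and with vanishing Chern classes in $\mathbb Q_\ell$-cohomology. If the Higgs field induced on $Z_{0,k}$
is zero, then so is the one induced on $Z_{1,k}$.
\end{lem}

\begin{proof}
Consider first $A\hookrightarrow\C$. By T.~Mochizuki \cite[Thm.~1.4]{Moc06}, $(H,\theta)|_U$ has a
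pluri-harmonic metric, which defines a local system $\mathbb M$. As $\theta$ is nilpotent, the
restrictions of this harmonic bundle to $Z_0$ and $Z_1$ are tame and purely imaginary. The Higgs field
vanishes on $Z_0$, so $\mathbb M|_{Z_0}$ is unitary, and therefore $\mathbb M|_{Z_1}$ is unitary. A tame
purely imaginary pluri-harmonic metric on a local system is unique up to flat automorphisms
\cite[Part~5]{Moc07}. So the metric is flat on $Z_1$ and the Higgs field vanishes there.

In general, stability bounds the maximal slope of the bundle $H$ in terms of $n$ and of an integer $b$
such that $T_{Y_A/A}(-\log B)(b)$ is globally generated. The Hilbert polynomial of $H$ is the one of
$\sO^{\oplus n}$. By Langer's boundedness theorem \cite[Thm.~4.2]{Lan04} all such $(H,\theta)$, for all
$A\to k$, occur in one family of finite type over $A$. In this family stability is an open condition,
the vanishing of the Chern classes is open and closed, and the conditions on $\theta$ are
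constructible. So the counterexamples form a constructible set with no point over
$A\hookrightarrow\C$. We conclude as in Proposition~\ref{prop:spread}.
\end{proof}

We use the inverse Cartier transform $C^{-1}$ of Ogus--Vologodsky \cite{OV07} in its logarithmic form
\cite{Sch08}, \cite[Appendix]{LSYZ19}. It depends on a lifting of $(Y_k,B_k)$ modulo $p^2$. For $p$
large with respect to $n$, it is an exact functor from logarithmic Higgs sheaves which are nilpotent of
order $\le n$ to logarithmic connections, with the following properties:
\begin{itemize}
\item[a)] $C^{-1}(H,0)=\Fr^*H$, and locally $C^{-1}(H,\theta)$ is $\Fr^*H$ with a connection of
$p$-curvature $\pm\Fr^*\theta$;
\item[b)] every logarithmic connection on a bundle of rank $n$ with nilpotent residues and nilpotent
$p$-curvature lies in the essential image.
\end{itemize}
Filtering $H$ by subsheaves such that $\theta$ is zero on the graded pieces, one sees that
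$C^{-1}(H,\theta)$ and $\Fr^*H$ have the same class in $K$-theory.

\begin{prop}\label{prop:app}
Let $N$ be a simple, globally nilpotent flat bundle on $U$ with unipotent monodromy along $B$. If
$N|_{Z_0}$ has vanishing $p$-curvatures, then so does $N|_{Z_1}$.
\end{prop}

\begin{proof}
Let $\overline N$ be the extension to $Y$ with nilpotent residues. Its rational Chern classes vanish
\cite[App.~B]{EV86}, and as a logarithmic connection it is slope stable, because $N$ is simple. For a
suitable model both properties hold on all geometric fibers. We also arrange that
Lemma~\ref{lem:higgs} and the assumptions on the $p$-curvature hold, and that all residue
characteristics are large.

Let $A\to k=\overline\F_p$. It lifts modulo $p^2$, so $\overline N_k=C^{-1}(H,\theta)$ by b). By a) the
sheaf $H$ is locally free. The relation ${\rm ch}_i(\overline N_k)=p^i\,{\rm ch}_i(H)$ shows that its
Chern classes vanish. A Higgs subsheaf of degree $\ge0$ yields a subconnection of the same rank and of
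degree $\ge0$, so $(H,\theta)$ is stable. By a) the Higgs field vanishes on $Z_{0,k}$. By
Lemma~\ref{lem:higgs} it vanishes on $Z_{1,k}$, and by a) again so does the $p$-curvature.
\end{proof}

\end{document}
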